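\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{xcolor,mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dy}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dn}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
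\DeclareMathOperator{\vc}{vc}

\title{Maximal Matching Is Optimal for\\ Vertex Cover in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The endpoints of a maximal matching form a $2$-approximate minimum vertex cover, and sublinear-time algorithms for vertex cover rest on this fact. They estimate the optimum within $2+\eps$ in $\Ot(n)$ time on every $n$-vertex graph, and they find a $2$-approximate cover in $O(n\beta\log n)$ time on graphs of neighborhood independence $\beta$. To our knowledge, it has been open whether a sublinear-time algorithm can beat the factor $2$. On bounded-degree graphs, $\Omega(n)$ queries were known to be necessary below ratio $7/6$, and only $\Omega(\sqrt n)$ queries below ratio $2$.

\smallskip

We prove that no such algorithm exists. For every $\eps>0$, estimating the size of a minimum vertex cover within $2-\eps$ requires $\Omega(n\Delta)$ queries on graphs of maximum degree $\Delta$, for all $\Delta$ from a constant up to $n$. This gives the optimal bounds $\Omega(n)$ for bounded degree, $\Omega(n\beta)$ for neighborhood independence $\beta$, and $\Omega(n^2)$ in general. The bounds are unconditional and allow randomization together with degree, neighbor and pair queries.

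\smallskip

The hard graphs are built from a random linear system on a high-dimensional expander. They also show that the sum-of-squares relaxation of vertex cover has integrality gap $2-\eps$ at degree $\Omega(n)$.
\end{abstract}

\section{Introduction}

Maximal matching (MM) is the basic tool of sublinear-time algorithms for minimum vertex cover. Parnas and Ron~\cite{PR07} initiated the study of estimating the optimum without reading the graph. Subsequent work~\cite{NO08,YYI09,ORRR12,Beh21} did so by simulating the randomized greedy algorithm for MM, and reached a $(2+\eps)$-approximation in $\Ot(n/\eps^2)$ time. Finding an MM takes $\Omega(n^2)$ time in general~\cite{ACK19}. Assadi and Solomon~\cite{AS19} showed that $O(n\beta\log n)$ time suffices when no neighborhood contains an independent set of size larger than $\beta$, and so obtained an actual $2$-approximate cover in sublinear time on these graphs.

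All of these algorithms stop at the ratio of MM. This paper addresses the following question:
\begin{quote}
\emph{Can a sublinear-time algorithm approximate vertex cover better than a maximal matching does?}
\end{quote}

For the size of a maximum matching, the corresponding answer is yes. The factor $2$ can be beaten in $n^{1+\eps}$ time~\cite{BRRS23} (see also~\cite{MRT25}), and additive error $\eps n$ is achievable in $n^{2-\Omega_\eps(1)}$ time~\cite{BKS23}.

For vertex cover, two incomparable lower bounds are known on bounded-degree graphs. Bogdanov, Obata and Trevisan~\cite{BOT02} proved that ratios below $7/6$ need $\Omega(n)$ queries. Trevisan (see~\cite{PR07}) proved that ratios below $2$ need $\Omega(\sqrt n)$ queries. Hardness of approximation~\cite{DS05,KR08,KMS18}, including the recently announced NP-hardness of every ratio below $2$~\cite{OAI26}, does not close this gap. A query lower bound must hold against unlimited computation, and a reduction that blows up the instance polynomially loses a polynomial in the number of queries.

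We show that the answer is no: any improvement on MM requires a number of queries that is linear in the size of the input.

\subsection{Our Contributions}

We use the adjacency array model of~\cite{AS19}, in which a query returns the degree of a vertex or its $i$-th neighbor. We also allow \emph{pair queries}, which ask whether two vertices are adjacent. Only queries are counted.

\begin{result}\label{res:main}
For every $\eps>0$ and every $\Delta$ between a constant $\Delta_0(\eps)$ and $n$, any randomized algorithm that estimates the size of a minimum vertex cover within a factor of $2-\eps$ on $n$-vertex graphs of maximum degree $\Delta$ makes $\Omega_\eps(n\Delta)$ queries.
\end{result}

The formal statement is Theorem~\ref{thm:main}. It holds for an infinite sequence of values of $n$, and its constants depend very poorly on $\eps$. We discuss three aspects of it.

\paragraph{Optimality.} The whole graph can be read with $O(n\Delta)$ queries, so the bound is tight at every density. In general graphs the complexity therefore jumps from $\Ot(n)$ at ratio $2+\eps$ to $\Theta(n^2)$ at ratio $2-\eps$.

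\paragraph{Additive Error.} Our instances have optimum either at most $(\frac12+\eps)n$ or at least $(1-\eps)n$. The lower bound thus also applies to estimates that are allowed a small additive error proportional to $n$, as in~\cite{PR07,NO08,YYI09,ORRR12}.

\paragraph{Bounded Neighborhood Independence.} Neighborhood independence is at most the maximum degree. Hence ratio $2-\eps$ needs $\Omega(n\beta)$ queries on graphs of neighborhood independence at most $\beta$, for $\beta\ge\Delta_0$. This is tight for estimates with additive error. The degrees in an independent set sum to at most $n\beta$~\cite{AS19}, so it has at most $\eps n$ vertices of degree above $\beta/\eps$. Reading the arrays of all other vertices takes $O(n\beta/\eps)$ queries and determines the optimum up to $\eps n$.

\subsection{Other Implications}

\begin{enumerate}[(a)]
\item \emph{Separation of vertex cover from matching.} The two problems have the same estimator at ratio $2+\eps$. Just below ratio $2$, matching takes close to $n$ time~\cite{BRRS23}, while vertex cover takes $\Omega(n^2)$.

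\item \emph{Almost bipartite graphs.} On bipartite graphs, K\H{o}nig's theorem and~\cite{BKS23} give additive error $\eps n$ in truly subquadratic time. Theorem~\ref{thm:main} shows that this fails if a few vertices may violate bipartiteness. It takes $\Omega(n^2)$ queries to tell a graph that becomes bipartite after deleting $2\eps n$ vertices from a graph with no independent set larger than $\eps n$.

\item \emph{Sum-of-squares.} Theorem~\ref{thm:sos} gives an integrality gap of $2-\eps$ at degree $\Omega(n)$. Earlier work gave $7/6$ at linear degree~\cite{Sch08}, $1.36$ at degree $n^{\Omega(1)}$~\cite{Tul09}, and $2-\eps$ for $n^{\Omega(1)}$ levels of the weaker Sherali--Adams hierarchy~\cite{CMM09}.
\end{enumerate}

\subsection*{Preliminaries and Notation}

We write $\alpha(G)$ for the size of a largest independent set and $\vc(G)=n-\alpha(G)$ for the size of a minimum vertex cover. The notation $\Ot$ hides polylogarithmic factors. A \emph{constant} is a quantity that depends only on $\eps$.

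Let $X$ be a family of $M$-element subsets of $[N]$, called \emph{cells}, that covers $[N]$. A \emph{face} is a subset of a cell. The \emph{link graph} of a face $S$ with $|S|\le M-2$ has a vertex for each $u\notin S$ such that $S\cup\{u\}$ is a face. The weight of the edge $uv$ is the number of cells containing $S\cup\{u,v\}$. We call $X$ a \emph{$\lambda$-expander} if the random walk on every link graph, including that of $S=\emptyset$, has second largest eigenvalue at most $\lambda$. We use two known facts about these objects.

\begin{fact}[\cite{KO18}; see also \cite{LSV05}]\label{fact:exist}
For all $M\ge3$ and $\lambda>0$ there is $D$ such that $\lambda$-expanders with cells of size $M$, in which every element lies in at most $D$ cells, exist for infinitely many $N$.
\end{fact}

\begin{fact}[\cite{KO20,AL20}]\label{fact:walk}
Take a uniformly random cell of a $\lambda$-expander in a uniformly random order, and let $S_i$ be the set of its first $i$ elements. For every real function $f$ and every $i\ge1$ smaller than the cell size,
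$\Var\big(\E[f(S_i)\mid S_{i+1}]\big)\le\big(\tfrac{i}{i+1}+\lambda\big)\Var f(S_i)$.
\end{fact}

We also use the Loomis--Whitney inequality~\cite{LW49}: if $E_1,\dots,E_h$ are events on a product of $h\ge2$ finite uniform spaces and $E_p$ does not depend on coordinate $p$, then $\Pr[\bigcap_pE_p]^{h-1}\le\prod_p\Pr[E_p]$. Standard facts about Hermite expansions can be found in~\cite[Chapter~11]{OD14}.

\section{Technical and Conceptual Highlights}

We start from a linear system $Ay=b$ in which any small constant fraction of the equations is linearly independent. An algorithm that reads few entries of $b$ cannot tell a satisfiable system from a random one. We need to turn $b$ into a graph, locally and with only a \emph{constant-factor} increase in size.

The local gadget works as follows. A vertex of the graph names $d$ sets of variables, which we call \emph{positions}, and gives a weight in $[-1,1]$ to each possible assignment of each position. A solution $y$ selects one weight per position, and we add up these $d$ weights. The sum exceeds $\eps\sqrt d$ for nearly half of the vertices. We put edges only between vertices whose sums nearly cancel for every solution, so these vertices are independent.

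Conversely, a large independent set yields a Lipschitz function of the weights with variance $\Omega(d)$. After smoothing, the gradient of this function is concentrated on a few assignments in each of $\Omega(d)$ positions. These assignments are candidates for a solution of the system.

If the positions were chosen independently from the whole system, the graph would have polynomial size. We choose all of them inside one cell of a bounded-degree high-dimensional expander, which makes the size linear. This creates the main difficulty. The equations near any one cell are always satisfiable, so candidates that depend on the surrounding positions give no contradiction. We must extract, for each variable, a short list of values that depends on \emph{that variable alone}.

Lemma~\ref{lem:decode} does this in three steps.
\begin{enumerate}
\item Changing one position moves the gradient by $O(1)$. So each position influences the candidates of only $O(1)$ others, and some two candidates can be predicted from disjoint sets of positions.
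\item Any two positions typically share many variables, and the two predictions must agree on them. Since the predictions are independent given the cell, they must use values that are popular within the cell.
\item All the positions together cover a tiny fraction of the cell. By expansion, popularity is therefore almost the same in all cells that contain a given variable.
\end{enumerate}
No loss in these steps depends on the alphabet or on the degree of the expander. This lets us choose the linear system last.

\subsubsection*{Technical Comparison with Prior Work}

The gadget follows the approach of the NP-hardness proof in~\cite{OAI26}, as we understand it. This covers the private weights on local assignments, the norm defined by consistent assignments, and the passage from an independent set to an odd Lipschitz function and its gradient. We claim no credit for these ideas, and we use no statement from that paper. Our contribution is a construction of linear size that is also hard for query algorithms, together with the decoding argument that it requires.

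Locally independent linear systems were used for query lower bounds in~\cite{BOT02,Yos11}, and our proof of local independence is the usual argument for expander codes~\cite{SS96}. The use of high-dimensional expanders to derandomize agreement tests is due to Dinur and Kaufman~\cite{DK17}. Hiding edges among edges to dummy vertices goes back to~\cite{PR07}. The pseudo-expectation in Section~\ref{sec:sos} is that of~\cite{Gri01,Sch08,Tul09}.

\section{A Linear System on an Expander}\label{sec:system}

Let $X$ be as in Fact~\ref{fact:exist}, let $R$ be a positive integer, and let $r=(M-1)D$. Let $\F$ be a field of prime order at least $Rr$. Each $u\in[N]$ has a variable $y_u$ with values in $\Sigma:=\F^r$.

For every cell and every pair $\{u,v\}$ inside it, we create $R$ equations of the form
\[
\langle c_{e,u},y_u\rangle+\langle c_{e,v},y_v\rangle=b_e .
\]
If $u$ lies in $D_u$ cells, put $r_u=(M-1)D_u$. Then $u$ occurs in $Rr_u$ equations, and the total number of equations is $m=\frac R2\sum_ur_u$. We take $c_{e,u}=(1,\zeta,\dots,\zeta^{r_u-1},0,\dots,0)$, with a different $\zeta\in\F$ for each equation at $u$. Any $r_u$ of the vectors at $u$ are then linearly independent.

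Write the system as $Ay=b$. Under $\Dy$ we set $b=Ay$ for a uniformly random $y$. Under $\Dn$ the vector $b\in\F^m$ is uniformly random.

For $z\in\F^m$, let $|z|$ be its number of nonzero entries. The \emph{width} of a linear form in $y$ is the number of variables $y_u$ on which it depends.

\begin{lemma}\label{lem:indep}
Suppose $\lambda\le1/(4R)$, and let $q_0=m/(4R^2r)$. If $|z|\le q_0$, then $z^{\top}A$ has width at least $|z|/(Rr)$. In particular, any $\lfloor q_0\rfloor$ entries of $b$ are uniform and independent under $\Dy$.
\end{lemma}
\begin{proof}
View the equations as the edges of a multigraph on $[N]$. Its random walk is the walk on the link graph of $\emptyset$. Let $z\neq0$, let $S$ be the set of variables occurring in the support of $z$, and let $\vol(S)=\sum_{u\in S}Rr_u$. Then $2|z|\le\vol(S)\le2|z|Rr$, so $\vol(S)/(2m)\le1/(4R)$. Let $\deg_S(u)$ count the equations between $u$ and $S$. The eigenvalue bound gives
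\[
\sum_{u\in S}\deg_S(u)\le\Big(\lambda+\frac{\vol(S)}{2m}\Big)\vol(S)\le\frac{\vol(S)}{2R}.
\]
Hence the variables of $S$ with $\deg_S(u)>r_u$ have volume at most $\vol(S)/2$. The remaining ones have volume at least $|z|$, so there are at least $|z|/(Rr)$ of them. Each occurs in between $1$ and $r_u$ equations of the support, and its coefficient vectors in these equations are independent. So $z^\top A$ depends on each of them.

In particular, any $\lfloor q_0\rfloor$ rows of $A$ are linearly independent, which gives the last assertion.
\end{proof}

Given lists $\mathcal L(u)\subseteq\Sigma$, an equation on $\{u,v\}$ is \emph{list-satisfied} if some pair of values in $\mathcal L(u)\times\mathcal L(v)$ satisfies it.

\begin{lemma}\label{lem:unsat}
Let $L\ge1$ and $\gamma\in(0,1)$, and suppose $R\ge8L/\gamma$ and $|\F|\ge(4L^2)^{2/\gamma}$. With probability at least $1-2^{-m}$ over $b\sim\Dn$, no lists of size at most $L$ list-satisfy $\gamma m$ equations.
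\end{lemma}
\begin{proof}
We may take each list to be a sequence of exactly $L$ values. Only the first $r_u$ coordinates of a value of $y_u$ matter, so there are at most $|\F|^{2Lm/R}\le|\F|^{\gamma m/4}$ choices of lists. For fixed lists, the equations are list-satisfied independently, each with probability at most $L^2/|\F|$. The failure probability is at most $|\F|^{\gamma m/4}\,2^m\,(L^2/|\F|)^{\gamma m}\le2^{-m}$.
\end{proof}

\section{Hard Graphs of Bounded Degree}\label{sec:graph}

We now turn the system into a graph. The following theorem already gives the $\Omega(n)$ lower bound for bounded degree.

\begin{theorem}\label{thm:core}
For every $\eps\in(0,1/10)$ there are constants $\Delta_1,c_1,\delta_1>0$ such that the following holds for infinitely many $n_0$. There are an $n_0$-vertex graph $\widehat G$ of maximum degree at most $\Delta_1$, distributions $\Dy,\Dn$ on vectors $b$, and a spanning subgraph $G_b$ of $\widehat G$ for each $b$, such that:
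\begin{enumerate}[(i)]
\item whether a given edge of $\widehat G$ belongs to $G_b$ is determined by $c_1$ fixed entries of $b$;
\item any set of at most $\delta_1n_0$ entries of $b$ is uniformly distributed under both $\Dy$ and $\Dn$;
\item under $\Dy$, the graph $G_b$ has two disjoint independent sets, each of size at least $(\frac12-\eps)n_0$;
\item under $\Dn$, we have $\alpha(G_b)\le2\eps n_0$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\paragraph{Seeds.} Let $d\ge2$ and $k$ be integers. A \emph{seed} is a tuple $x=(T_1,\dots,T_d)$ of $k$-element subsets of $[N]$, called positions, whose union is a face. Two seeds are \emph{neighbors} if they differ in exactly one position. A \emph{random seed} is drawn by choosing a uniform cell $\Lambda$ and then $d$ independent uniform $k$-subsets of $\Lambda$.

A \emph{label} of a position $T_j$ is a map $T_j\to\Sigma$. We identify it with an element of $\Sigma^k$ by listing $T_j$ in increasing order. Consider the assignments to $\bigcup_jT_j$ that satisfy every equation with both variables in this union. Let $\Sat(x)$ be the set of tuples $(a_1,\dots,a_d)$ obtained by restricting one such assignment to the $d$ positions. For $v\in\R^{[d]\times\Sigma^k}$ define the seminorm
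\[
\|v\|_x=\max_{(a_1,\dots,a_d)\in\Sat(x)}\ \sum_{j=1}^d|v(j,a_j)|,
\]
which we take to be $0$ if $\Sat(x)$ is empty.

The core of the proof is the next lemma, proved in Section~\ref{sec:decode}.

\begin{lemma}[Decoding]\label{lem:decode}
For every $\tau\in(0,1)$ and every sufficiently large $d$, there are $k,M,L$ and $\gamma\in(0,1)$, depending only on $\tau$ and $d$, with the following property. Take any system as in Section~\ref{sec:system} on a $\frac1{4M}$-expander with cells of size $M$. Suppose a map $\Gamma$ from seeds to $\R^{[d]\times\Sigma^k}$ satisfies:
\begin{enumerate}[(G1)]
\item $\langle\Gamma(x),v\rangle\le\|v\|_x$ for all $x$ and $v$;
\item $\|\Gamma(x)-\Gamma(x')\|_2\le2$ for all neighbors $x,x'$;
\item $\E\|\Gamma(x)\|_2^2\ge2\tau d$ for a random seed $x$.
\end{enumerate}
Then some lists of size at most $L$ list-satisfy at least $\gamma m$ equations.
\end{lemma}

\paragraph{Parameters.} We choose the constants in the following order.
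\begin{enumerate}
\item Set $\tau=\frac{\eps^3}{16}2^{-8/\eps^3}$. Take $d$ large enough for Lemma~\ref{lem:decode} and Claim~\ref{clm:yes}, and so that $t:=\eps\sqrt d\ge2$.
\item Take $k,M,L,\gamma$ from Lemma~\ref{lem:decode}.
\item Set $R=\lceil8L/\gamma\rceil$ and $\lambda=1/(4\max\{M,R\})$, and take $D$ from Fact~\ref{fact:exist}.
\item Take $\F$ large enough for Section~\ref{sec:system} and Lemma~\ref{lem:unsat}.
\end{enumerate}
Only $N$ tends to infinity.

\paragraph{The Graph.} A \emph{point} is a pair $p=(x,w)$ of a seed and a table of weights $w\in[-1,1]^{[d]\times\Sigma^k}$. We write $-p=(x,-w)$. A \emph{walk} is a finite sequence of moves of two kinds:
\begin{itemize}
\item from $(x,w)$ to $(x,w')$, at cost $\|w-w'\|_x$;
\item from $(x,w)$ to $(x',w)$ for a neighbor $x'$ of $x$, at cost $2$.
\end{itemize}
Let $\dist(p,p')$ be the infimum of the costs of walks from $p$ to $p'$. Negation preserves costs.

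Let $W=\{-1+(2i-1)/d:i\in[d]\}$. A vertex of $G_b$ is a tuple $(\Lambda,x,w,i)$, where $\Lambda$ is a cell, $x$ is a seed inside $\Lambda$, $w\in W^{[d]\times\Sigma^k}$, and $1\le i\le\lceil1/\eps\rceil$. Its point is $(x,w)$. Two distinct vertices with points $p$ and $p'$ are adjacent if some walk from $p$ to $-p'$ has cost at most $2t$. This relation is symmetric.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Both $n_0$ and $m$ are constant multiples of $|X|$, so (ii) follows from Lemma~\ref{lem:indep}.

Neighboring seeds share a position, and each variable lies in at most $D$ cells. So each seed has $O(1)$ neighbors and carries $O(1)$ vertices. A walk of cost at most $2t$ changes the seed at most $t$ times. Let $\widehat G$ join two vertices whenever their seeds are within $t$ such changes. This graph has bounded degree. The presence of an edge in $G_b$ depends only on the sets $\Sat(x)$ for $O(1)$ nearby seeds, which proves (i). The next claim proves (iii).

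\begin{claim}\label{clm:yes}
For $y\in\Sigma^N$ define $\varphi_y(x,w)=\sum_jw(j,y|_{T_j})$. The number of vertices with $\varphi_y>t$ does not depend on $y$, and is at least $(\frac12-\eps)n_0$. If $Ay=b$, these vertices form an independent set, and so do the equally many vertices with $\varphi_y<-t$.
\end{claim}
\begin{proof}
For fixed $x$ and $y$ and a uniform table $w$, the value $\varphi_y$ is a sum of $d$ independent uniform elements of $W$. These are symmetric, are bounded by $1$, and have variance $(1-d^{-2})/3$. By the Berry--Esseen theorem, $\Pr[\varphi_y>t]$ tends to the probability that a standard Gaussian exceeds $\sqrt3\eps$. This limit is greater than $\frac12-\eps$.

Suppose $y$ satisfies the equations inside every seed on a walk. A move of the first kind changes $\varphi_y$ by at most its cost, by the definition of $\|\cdot\|_x$. A move of the second kind changes one summand, by at most $2$. Since $\varphi_y(-p')=-\varphi_y(p')$, adjacent vertices satisfy $|\varphi_y(p)+\varphi_y(p')|\le2t$.
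\end{proof}

\begin{claim}\label{clm:no}
If $\alpha(G_b)>2\eps n_0$, then some map $\Gamma$ satisfies (G1)--(G3).
\end{claim}
\begin{proof}
Take an independent set of more than $2\eps n_0$ vertices. If some walk from $(x,w)$ to $(x,-w)$ costs at most $2t$, then the vertices $(\Lambda,x,w,\cdot)$ form a clique of size $\lceil1/\eps\rceil$. Vertices of this kind therefore account for at most $\eps n_0$ members of the independent set. Let $I$ be the set of points of the other members. Then $\dist(p,-p')\ge2t$ for all $p,p'\in I$. Also, a random seed with a uniform table of weights from $W$ lies in $I$ with probability at least $\eps$.

Define
\[
f(p)=\max\{0,\,2t-\dist(p,I)\},\qquad F(p)=\tfrac12\big(f(p)-f(-p)\big).
\]
The function $F$ is odd, is $1$-Lipschitz with respect to $\dist$, and equals $t$ on $I$.

Let $\psi=2\Phi-1$, where $\Phi$ is the standard Gaussian distribution function. The map $\psi$ is odd and $1$-Lipschitz, and it sends a standard Gaussian to a uniform element of $[-1,1]$. For $g\in\R^{[d]\times\Sigma^k}$ put $F_x(g)=F(x,\psi(g))$, with $\psi$ applied to each coordinate. Then
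\begin{equation}\label{eq:lip}
|F_x(g)-F_x(g')|\le\|g-g'\|_x,\qquad |F_x(g)-F_{x'}(g)|\le2\quad\text{for neighbors }x,x'.
\end{equation}

From now on $g$ is a standard Gaussian vector. Rounding $\psi(g)$ to the nearest table with entries in $W$ gives a uniform such table, at cost at most $1$. Hence
\[
\E_{x,g}F_x(g)^2\ge\eps(t-1)^2\ge\kappa d,\qquad\text{where }\kappa:=\eps^3/4 .
\]
Let $V_i$ be the squared norm of the degree-$i$ Hermite component of $F_x$, averaged over $x$. Then $\sum_iV_i\ge\kappa d$, and $V_0=0$ because $F_x$ is odd. Since $\|v\|_x\le\sqrt d\,\|v\|_2$, inequality~\eqref{eq:lip} gives $\sum_iiV_i=\E\|\nabla F_x\|_2^2\le d$. Therefore the degrees $1\le i\le2/\kappa$ carry total mass at least $\kappa d/2$.

Now smooth: let $H_x(g)=\E_{g'}F_x\big((g+g')/\sqrt2\big)$, where $g'$ is an independent standard Gaussian vector. This multiplies the degree-$i$ component by $2^{-i/2}$, so
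\[
\E_{x,g}\|\nabla H_x(g)\|_2^2=\sum_ii\,2^{-i}V_i\ge2^{-2/\kappa}\,\kappa d/2=2\tau d .
\]
Fix $g$ for which the average over $x$ is at least $2\tau d$, and set $\Gamma(x)=\nabla H_x(g)$. This gives (G3).

The first inequality in~\eqref{eq:lip} passes to $H_x$ by averaging, and differentiating it gives (G1). For (G2), let $v$ be a unit vector. Gaussian integration by parts gives
\[
\langle\Gamma(x)-\Gamma(x'),v\rangle=\E_{g'}\Big[\langle v,g'\rangle\,(F_x-F_{x'})\big((g+g')/\sqrt2\big)\Big]\le2 ,
\]
by the second inequality in~\eqref{eq:lip}.
\end{proof}

Property (iv) now follows from Claim~\ref{clm:no} and Lemmas~\ref{lem:decode} and~\ref{lem:unsat}.
\end{proof}

\section{Decoding an Independent Set}\label{sec:decode}

In this section we prove Lemma~\ref{lem:decode}. Let $K=16/\tau^2$, and assume $d>4(K+1)^2/\tau^2$. Set
\[
\theta=\Big(\frac{\tau^3}{16\,d\,2^d}\Big)^{d},\qquad
\gamma_0=\frac{\tau}{4d^23^d},\qquad
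\eta=\frac{\gamma_0\theta^2}{8},\qquad
s=\Big\lceil\frac{256\,d}{\gamma_0\eta^2}\Big\rceil ,
\]
and take
\[
k=s^2,\qquad M=s^3,\qquad L=\lceil2/\eta\rceil,\qquad\gamma=\gamma_0/128 .
\]
Two positions share $k^2/M=s$ variables on average, while all positions together cover at most a $d/s$ fraction of the cell. Throughout, $(\Lambda,x)$ is a random cell together with a random seed inside it.

Applying (G1) to the signs of $\Gamma(x)$ on the block $\{j\}\times\Sigma^k$ gives
\begin{equation}\label{eq:l1}
\sum_{a\in\Sigma^k}|\Gamma(x)(j,a)|\le1\qquad\text{for all }x\text{ and }j.
\end{equation}
For $j\in C\subseteq[d]$, define the \emph{prediction} of position $j$ from the positions in $C$ by
\[
P_j^C(a)=\E\big[\,|\Gamma(x)(j,a)|\ \big|\ \Lambda,\ (T_p)_{p\in C}\big].
\]
By~\eqref{eq:l1}, $\sum_aP_j^C(a)\le1$. We write $P_j^{-p}$ when $C=[d]\setminus\{p\}$. Call $(j,a)$ \emph{heavy} if $|\Gamma(x)(j,a)|\ge\tau$.

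Our first claim says that if a label survives the resampling of each single position outside $C$, then it can be predicted from $C$ alone.

\begin{claim}\label{clm:lw}
With probability at least $1-\tau/4$, the following holds for all $j\in C\subseteq[d]$ and all labels $a$. If $(j,a)$ is heavy and $P_j^{-p}(a)\ge\tau/2$ for every $p\notin C$, then $P_j^C(a)\ge\theta$.
\end{claim}
\begin{proof}
Fix $j$ and $C$, and let $h=d-|C|$. For $h\le1$ the conclusion is immediate, as $\theta\le\tau/2$.

Let $h\ge2$, and condition on $\Lambda$ and the positions in $C$. For $p\notin C$, the event $P_j^{-p}(a)\ge\tau/2$ does not depend on $T_p$. By Markov's inequality it has probability at most $2P_j^C(a)/\tau$. By Loomis--Whitney, all $h$ of these events occur with probability at most
\[
\big(2P_j^C(a)/\tau\big)^{h/(h-1)}\le\frac4{\tau^2}\,P_j^C(a)^{1+1/(h-1)} .
\]
The sum of this bound over all $a$ with $P_j^C(a)<\theta$ is at most $4\theta^{1/d}/\tau^2$. A union bound over the at most $d\,2^d$ choices of $(j,C)$ finishes the proof.
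\end{proof}

\begin{claim}\label{clm:disjoint}
There are fixed disjoint sets $C,C'\subseteq[d]$ and indices $j\in C$ and $j'\in C'$ with the following property. With probability at least $\gamma_0$, some $(a_1,\dots,a_d)\in\Sat(x)$ has $P_j^C(a_j)\ge\theta$ and $P_{j'}^{C'}(a_{j'})\ge\theta$.
\end{claim}
\begin{proof}
For each $x$, choose a tuple $(a_1,\dots,a_d)\in\Sat(x)$ that maximizes the size of $J=\{j:(j,a_j)\text{ is heavy}\}$. If $\Sat(x)$ is empty, put $J=\emptyset$. Apply (G1) to the vector that equals the sign of $\Gamma(x)$ on heavy coordinates and is zero elsewhere. Together with~\eqref{eq:l1}, this gives
\[
|J|\ge\sum_{(j,a)\text{ heavy}}|\Gamma(x)(j,a)|\ge\|\Gamma(x)\|_2^2-\tau d .
\]
By (G3), $\E|J|\ge\tau d$. Since $|J|\le d$, we have $|J|\ge\tau d/2$ with probability at least $\tau/2$. With probability at least $\tau/4$, the event of Claim~\ref{clm:lw} holds as well. Consider such an outcome.

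For $j\in J$ let
\[
C_j=\{j\}\cup\{p\ne j:P_j^{-p}(a_j)<\tau/2\}.
\]
Claim~\ref{clm:lw} gives $P_j^{C_j}(a_j)\ge\theta$.

Fix $p$, and obtain $x'$ from $x$ by resampling $T_p$ inside $\Lambda$. For each $j\in J\setminus\{p\}$ with $p\in C_j$, the absolute value of coordinate $(j,a_j)$ drops by at least $\tau/2$ in expectation. So this coordinate contributes at least $\tau^2/4$ to $\E_{x'}\|\Gamma(x)-\Gamma(x')\|_2^2$, which is at most $4$ by (G2). Hence each $p$ lies in at most $K+1$ of the sets $C_j$.

It follows that at most $d(K+1)^2$ ordered pairs $(j,j')\in J^2$ have $C_j\cap C_{j'}\ne\emptyset$. This is less than $|J|^2$ by the choice of $d$, so some pair has disjoint sets. There are at most $d^23^d$ possibilities for $(j,j',C_j,C_{j'})$, and one of them occurs with probability at least $\gamma_0$.
\end{proof}

Fix $j,j',C,C'$ as in Claim~\ref{clm:disjoint}. For $u\in\Lambda$ and $\sigma\in\Sigma$, define the \emph{popularity} of $\sigma$ at $u$ in the cell $\Lambda$ by
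\[
\mu_\Lambda(u,\sigma)=\E\Big[\sum_{a':\,a'(u)=\sigma}|\Gamma(x)(j',a')|\ \Big|\ \Lambda,\ u\in T_{j'}\Big].
\]
Since $j'\in C'$, replacing $|\Gamma(x)(j',a')|$ by $P_{j'}^{C'}(a')$ does not change this expectation.

\begin{claim}\label{clm:popular}
With probability at least $\gamma_0/2$, some label $a$ of $T_j$ satisfies all equations inside $T_j$ and has $\mu_\Lambda(u,a(u))\ge\eta$ for at least $k/2$ variables $u\in T_j$.
\end{claim}
\begin{proof}
Condition on $\Lambda$ and the positions in $C$. The positions in $C'$ remain independent and uniform. At most $1/\theta$ labels $a$ have $P_j^C(a)\ge\theta$. Consider one of them for which the set $U=\{u\in T_j:\mu_\Lambda(u,a(u))<\eta\}$ has size at least $k/2$. Define
\[
Z=\sum_{u\in U\cap T_{j'}}\ \sum_{a':\,a'(u)=a(u)}P_{j'}^{C'}(a'),\qquad \nu=\E|U\cap T_{j'}|=\frac{|U|k}M\ge\frac s2 .
\]
Then $\E Z=\frac kM\sum_{u\in U}\mu_\Lambda(u,a(u))\le\eta\nu$.

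Suppose some label $a'$ with $P_{j'}^{C'}(a')\ge\theta$ agrees with $a$ on $T_j\cap T_{j'}$. Then $Z\ge\theta\,|U\cap T_{j'}|$, so either $Z\ge\theta\nu/2$ or $|U\cap T_{j'}|<\nu/2$. The first event has probability at most $2\eta/\theta$, by Markov's inequality. The second has probability at most $4/\nu\le8/s$ by Chebyshev's inequality, since a hypergeometric variable has variance at most its mean.

Summing over $a$, the probability that any such label has an agreeing $a'$ is at most
\[
\frac1\theta\Big(\frac{2\eta}\theta+\frac8s\Big)\le\frac{\gamma_0}2 .
\]
The labels $a_j$ and $a_{j'}$ in Claim~\ref{clm:disjoint} agree on $T_j\cap T_{j'}$, and $a_j$ satisfies all equations inside $T_j$. So with probability at least $\gamma_0-\gamma_0/2$, the label $a_j$ is as required.
\end{proof}

It remains to remove the dependence on the cell. Let $\mu(u,\sigma)$ be the average of $\mu_\Lambda(u,\sigma)$ over the cells $\Lambda$ that contain $u$.

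\begin{claim}\label{clm:cell}
For every $u$, we have $\E_{\Lambda\ni u}\sum_\sigma\big(\mu_\Lambda(u,\sigma)-\mu(u,\sigma)\big)^2\le4d/s$.
\end{claim}
\begin{proof}
The sets $\Lambda\setminus\{u\}$ with $\Lambda\ni u$ form a $\lambda$-expander with cells of size $M-1$, where $\lambda=1/(4M)$. Let $S$ be a uniform $h$-subset of such a cell, where $1\le h\le dk$. Iterating Fact~\ref{fact:walk}, every real function $f$ satisfies
\begin{equation}\label{eq:sampler}
\Var\big(\E[f(S)\mid\Lambda]\big)\le\prod_{i=h}^{M-2}\frac{i\,(1+2\lambda)}{i+1}\cdot\Var f(S)\le\frac{2h}{M-1}\,\E f(S)^2\le\frac{4d}s\,\E f(S)^2 .
\end{equation}
Summing over coordinates extends this to vector-valued $f$.

Now draw $x$ inside $\Lambda$ conditioned on $u\in T_{j'}$, and let $S=(\bigcup_pT_p)\setminus\{u\}$. The law of $|S|$ does not depend on $\Lambda$. Given $\Lambda$ and $|S|$, the set $S$ is a uniform subset of $\Lambda\setminus\{u\}$ of that size. Given $\Lambda$ and $S$, the seed is uniform among the seeds with union $S\cup\{u\}$ and with $u\in T_{j'}$, and this law does not depend on $\Lambda$.

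Because $\Gamma$ is a function of the seed alone, it follows that $\mu_\Lambda(u,\cdot)=\E[f(S)\mid\Lambda]$ for a function $f$ of $S$ with values in $\R^\Sigma$. By~\eqref{eq:l1}, $\|f(S)\|_2\le\|f(S)\|_1\le1$. Apply~\eqref{eq:sampler} for each value of $|S|$, and average using convexity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Let $\mathcal L(u)=\{\sigma:\mu(u,\sigma)\ge\eta/2\}$. Since $\sum_\sigma\mu(u,\sigma)\le1$, each list has size at most $L$.

Call $u\in\Lambda$ \emph{bad} if $|\mu_\Lambda(u,\sigma)-\mu(u,\sigma)|\ge\eta/2$ for some $\sigma$. By Claim~\ref{clm:cell}, a uniform element of a uniform cell is bad with probability at most $16d/(s\eta^2)\le\gamma_0/16$. So the probability that more than $k/4$ elements of $T_j$ are bad is at most $\gamma_0/4$.

Combine this with Claim~\ref{clm:popular}. With probability at least $\gamma_0/4$, some label $a$ satisfies all equations inside $T_j$ and has $a(u)\in\mathcal L(u)$ for at least $k/4$ variables $u\in T_j$. These variables span at least a $1/32$ fraction of the pairs in $T_j$, and all equations on those pairs are list-satisfied.

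Finally, a uniform pair in $T_j$ is a uniform pair in a uniform cell, and each pair in each cell carries exactly $R$ equations. Hence at least a $\gamma_0/128=\gamma$ fraction of all equations is list-satisfied.
\end{proof}

\section{The Lower Bound at Every Density}\label{sec:dense}

We now prove Result~\ref{res:main}.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/10)$ there are $\delta,\Delta_0>0$ such that the following holds for infinitely many $n$ and every integer $\Delta$ with $\Delta_0\le\Delta\le n$. Given an $n$-vertex graph $G$ of maximum degree at most $\Delta$, any randomized algorithm needs at least $\delta n\Delta$ degree, neighbor and pair queries to distinguish the following cases with probability $2/3$:
\begin{itemize}
\item $G$ has two disjoint independent sets, each of size at least $(\frac12-\eps)n$;
\item $\alpha(G)\le\eps n$.
\end{itemize}
\end{theorem}

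The values of $\vc(G)$ in the two cases differ by a factor of at least $(1-\eps)/(\frac12+\eps)\ge2-6\eps$, so Result~\ref{res:main} follows.

We prove the theorem with $6\eps$ in place of $\eps$ in the two cases, which suffices after rescaling. Starting from Theorem~\ref{thm:core}, we first make all degrees independent of $b$. We then hide the edges, so that learning an entry of $b$ costs $\Omega(\Delta)$ queries on average.

\paragraph{Fixing the Degrees.} Let $B=\lceil\Delta_1/\eps\rceil$. Make $B^2$ copies of every vertex of $\widehat G$, and call the resulting $n_1=B^2n_0$ vertices \emph{ordinary}. Give each vertex $u$ of $\widehat G$ exactly $\Delta_1$ ports, one for each incident edge of $\widehat G$ and the rest unused. Each port has $B$ new \emph{ballast} vertices.
\begin{itemize}
\item If $uv$ is an edge of $G_b$, join corresponding copies of $u$ and $v$. Also join the ballast vertices of its two ports by a complete bipartite graph.
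\item At every other port of $u$, split the copies of $u$ into $B$ fixed groups of size $B$, and join the $i$-th ballast vertex to the $i$-th group.
\end{itemize}
Call the result $H_b$. Ordinary vertices have degree $\Delta_1$ and induce $B^2$ disjoint copies of $G_b$. Ballast vertices have degree $B$, and their number is $\Omega(n_1)$ and at most $\eps n_1$. The neighborhood of each vertex is determined by $O(1)$ entries of $b$. All the graphs $H_b$ lie in one graph $\widehat H$ of maximum degree at most $2B$.

\paragraph{Hiding the Edges.} Let $n=\lceil(1+3\eps)n_1\rceil$. Relabel $H_b$ at random: a \emph{name} $a$ plays the role of the vertex $\pi(a)$, where $\pi$ is a uniform permutation that preserves the two classes, ordinary and ballast.

Partition the names, independently of $\pi$, into blocks with sizes between $\lfloor\Delta/4\rfloor$ and $2\lfloor\Delta/4\rfloor$. Join each block completely to its own set of $\rho=\lfloor\eps\lfloor\Delta/4\rfloor\rfloor$ new \emph{screen} vertices. There are at most $2\eps n_1$ screen vertices. Add isolated vertices to reach $n$ vertices in total. For $\Delta_0$ large enough, the maximum degree is at most $\Delta$ and $\rho=\Omega(\Delta)$.

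The arrays of screen vertices are fixed. In the array of a name $a$, the $H_b$-neighbors, taken in a fixed order, occupy uniformly random distinct locations $\iota(a,1),\iota(a,2),\dots$. The screen vertices fill the other locations in a uniformly random order.

At most $4\eps n$ vertices are not ordinary. Under $\Dy$, the final graph therefore has two disjoint independent sets of size at least $(\frac12-3\eps)n$. Under $\Dn$, its independence number is at most $6\eps n$ with probability $1-o(1)$.

\paragraph{Counting Useful Queries.} Assume that the algorithm never repeats a query. We define \emph{hits} and \emph{exposed} names by induction on time. A query is a hit if it is
\begin{itemize}
\item a neighbor query at a name whose answer is also a name, or
\item a pair query on two names, not both exposed, whose images under $\pi$ are adjacent in $\widehat H$.
\end{itemize}
The two names involved in a hit become exposed. Let $n_{\min}=\Omega(n)$ be the size of the smaller of the two classes.

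\begin{claim}\label{clm:hits}
There is a constant $c>0$ such that, for every $b$ and every $h\le n_{\min}/4$, an algorithm making $q\le ch\rho$ queries gets $h$ hits with probability at most $2^{-h}$.
\end{claim}
\begin{proof}
Fix the coins of the algorithm. For each name, also fix the order in which screen vertices are returned from its array as the algorithm encounters them. This order is uniform and independent of $\pi$ and $\iota$.

A \emph{record} lists the times of the first $h$ hits. For each hit it also lists the images under $\pi$ of the two names involved. For a neighbor query at $a$, it further lists the name returned and the index $i$ such that $\iota(a,i)$ is the location queried.

A record determines every answer up to the $h$-th hit, and so it determines the queries. Indeed, a neighbor query at a name that is not a hit returns the next screen vertex. A pair query on names that is not a hit is answered ``no'', unless both names are exposed, in which case $b$ and the record give the answer. All other queries have fixed answers.

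Thus each record prescribes some values of $\pi$ and $\iota$, and it can be the true record only if these prescriptions hold. We bound the sum, over all records, of the probability that they hold. Fix the times of the hits, and condition only on the values prescribed by the earlier hits. We sum over the possible entries for the next hit.
\begin{itemize}
\item For a neighbor query, the different entries with the same index $i$ describe disjoint events. Each of them requires $\iota(a,i)$ to be the location queried, which has conditional probability at most $1/\rho$. The sum is at most $B/\rho$.
\item For a pair query, one of the two names is unexposed. Given also the image of the other name, its image is uniform among at least $n_{\min}-2h\ge n_{\min}/2$ vertices. The sum is at most $4B/n_{\min}$.
\end{itemize}
Both bounds are at most $c'/\rho$ for a constant $c'$. The total is at most $\binom qh(c'/\rho)^h\le(ecc')^h$, which is at most $2^{-h}$ for $c=1/(2ec')$.
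\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given query access to $b$, a simulator draws $\pi$ and the array orders itself and runs the algorithm. It aborts at the $h$-th hit. To answer the queries it needs only the $H_b$-neighborhoods of the exposed names, so it reads $O(h)$ entries of $b$.

Choose $h=\Omega(n)$ with $h\le n_{\min}/4$ so that at most $\delta_1n_0$ entries are read. By Theorem~\ref{thm:core}(ii), every possible sequence of answers from $b$ has the same probability under $\Dy$ and $\Dn$. So the simulator's output has the same distribution in both cases.

By Claim~\ref{clm:hits}, an algorithm making at most $ch\rho=\Omega(n\Delta)$ queries then has acceptance probabilities under $\Dy$ and $\Dn$ that differ by at most $2^{1-h}$. A correct algorithm needs a difference of at least $1/3-o(1)$.
\end{proof}

\section{A Lower Bound for Sum-of-Squares}\label{sec:sos}

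A \emph{degree-$h$ pseudo-expectation} for independent set in a graph is a linear functional $\pE$ on real polynomials of degree at most $h$, in variables $Y_v$ indexed by the vertices. It must satisfy $\pE1=1$ and $\pE f^2\ge0$. It must also vanish on multiples of $Y_v^2-Y_v$ for every vertex $v$, and on multiples of $Y_vY_{v'}$ for every edge $vv'$. Substituting $1-Y_v$ gives the relaxation of vertex cover.

\begin{theorem}\label{thm:sos}
For every $\eps\in(0,1/10)$ and infinitely many $n$, some $n$-vertex graph of bounded degree has $\alpha\le2\eps n$ and admits a pseudo-expectation of degree $\Omega_\eps(n)$ with $\pE\sum_vY_v\ge(\frac12-\eps)n$.
\end{theorem}
\begin{proof}
Take $G_b$ from Section~\ref{sec:graph} with $\alpha(G_b)\le2\eps n_0$, so that $n=n_0$. Let $\omega=e^{2\pi i/|\F|}$, and write $\chi_\ell(y)=\omega^{\ell(y)}$ for a linear form $\ell$. Put $w_0=q_0/(3Rr)=\Omega(n)$.

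Call $\ell$ \emph{derivable} if $\ell=z^\top A$ for some $z$ with $|z|\le q_0/3$. By Lemma~\ref{lem:indep} this $z$ is unique. For forms of width at most $w_0$, set $\pE\chi_\ell=\omega^{\langle z,b\rangle}$ if $\ell$ is derivable and $\pE\chi_\ell=0$ otherwise. Extend $\pE$ linearly. It takes real values on real functions.

If the sum of two derivable forms has width at most $w_0$, then Lemma~\ref{lem:indep} shows that it is derivable, and its coefficient vector is the sum of the two coefficient vectors. This has two consequences.
\begin{itemize}
\item On forms of width at most $w_0/2$, the relation ``$\ell-\ell'$ is derivable'' is an equivalence relation. The matrix $(\pE\chi_{\ell-\ell'})$ is block diagonal, with one block per class. A class with representative $\ell_0$ has entries $\pE\chi_{\ell-\ell_0}\cdot\overline{\pE\chi_{\ell'-\ell_0}}$. So the matrix is positive semidefinite.
\item If $\ell$ has width at most $w_0-2$ and $A_e$ is a row of $A$, then $\pE\chi_{\ell+cA_e}=\omega^{cb_e}\,\pE\chi_\ell$ for all $c\in\F$. So multiplying by the indicator that equation $e$ holds does not change $\pE$.
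\end{itemize}

For a vertex $v$ with point $p$, substitute for $Y_v$ the indicator of $\varphi_y(p)>t$. This is a Boolean function of at most $dk$ variables $y_u$. Hence $\pE$ is defined on polynomials of degree $\Omega(n)$ and is nonnegative on squares.

Let $vv'$ be an edge. By the proof of Claim~\ref{clm:yes}, $Y_vY_{v'}=0$ whenever $y$ satisfies the $O(1)$ equations inside the seeds of a walk witnessing the edge. Multiplying by the indicators of these equations shows that $\pE[fY_vY_{v'}]=0$ for every $f$ of the allowed degree.

Finally, by Claim~\ref{clm:yes}, $\sum_vY_v$ is a constant function of $y$ with value at least $(\frac12-\eps)n$.
\end{proof}

\end{document}
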